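\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\sym}[1]{\mathfrak{S}_{#1}}
\newcommand{\can}[1]{\mathfrak{s}_{#1}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\HY}{\mathrm{HY}}
\newcommand{\Kh}{\mathrm{KH}}
\newcommand{\tb}{\mathrm{tb}}

\title{Bar-Natan's Khovanov homology detects exotic closed four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using symmetric classes in the Bar-Natan homology of cables we prove an adjunction inequality for Rasmussen's invariant in a family of closed four-manifolds. We deduce, without gauge theory, that $(S^1\times S^3)\#4\CP\#16\CPb$ has an exotic smooth structure which stays exotic under any number of connected sums with itself.
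\end{abstract}

\maketitle

\section{Introduction}

In \cite{rasmussen} Rasmussen obtained from Khovanov homology an invariant $s(K)$ which bounds the smooth slice genus of a knot. This raised the problem of whether Khovanov homology can distinguish smooth structures on a closed four-manifold. Let $X$ be a smooth, connected, oriented four-manifold and let $X^\circ$ be the complement of an open ball. A natural test is the inequality
\begin{equation}\label{eq:adj}
s(K)+[\Sigma]^2\leq 2g(\Sigma),
\end{equation}
where $K$ is a knot in the new boundary sphere of $X^\circ$ and $\Sigma\subset X^\circ$ is a smooth, connected, oriented surface with boundary $K$. We say that $X$ \emph{satisfies} \eqref{eq:adj} if it holds for all $K$ and $\Sigma$.

Manolescu, Marengon, Sarkar and Willis \cite{mmsw} proved \eqref{eq:adj} for null-homologous surfaces in connected sums of $\CPb$, and Ren \cite{ren} removed the homological hypothesis. Ren and Willis \cite{rw} then used Khovanov homology to distinguish homeomorphic compact four-manifolds with boundary; see also Nahm \cite{nahm}. As far as we know the closed oriented case has remained open. There, slicing knots has detected exotic structures only with the help of gauge theory, as in \cite{mmp}.

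In this paper we settle the closed case. We construct closed manifolds which satisfy \eqref{eq:adj} and are homeomorphic to manifolds which do not. Our examples have non-trivial fundamental group, the basic ones infinite cyclic, and we say nothing about the simply connected case. That their homeomorphism types carry exotic structures can also be seen by gauge theory. The point is that Khovanov homology sees them, and that it continues to do so after arbitrarily many connected sums.

A surface in a handlebody gives rise to a cable of the attaching link with strands running in both directions \cite{mn}, so we need to control such cables. We use the idea of Mackaay and Turner \cite{mt}. In Bar-Natan's theory a cable has one canonical generator for each orientation, and the symmetric group permutes these generators. The symmetric classes are those killed by contracting neighbouring strands, and they can be studied by an induction in which some strands are left free. We run an induction of this kind in the link splitting deformation of Batson and Seed \cite{bs}. There a symmetric class can be extracted by dividing by differences of the deformation parameters, and this costs nothing in the grading which occurs in Ng's Thurston--Bennequin bound \cite{ng}.

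Section \ref{sec:def} sets up the deformed theory. Section \ref{sec:cables} constructs the symmetric classes, the outcome being Theorem \ref{thm:class}. In Section \ref{sec:handle} we use them to bound surfaces in Legendrian handlebodies. In Section \ref{sec:closed} we build closed manifolds whose infinite cyclic covers are exhausted by pieces of such handlebodies, and prove the main results, Theorems \ref{thm:adj} and \ref{thm:exotic}.

\section{Defining weighted Bar-Natan theory}\label{sec:def}

\subsection{Bar-Natan theory}\label{subsec:bn}
We work over $\bQ$ with the Frobenius algebra $\bQ[H,x]/(x^2-H^2)$, whose counit sends $1$ to $0$ and $x$ to $1$. Completing the square identifies it with the algebra of \cite{barnatan}. The complex of an oriented link has a homological grading $i$ and a quantum grading $j$, and $H$ has bidegree $(0,-2)$. Setting $H=0$ gives Khovanov homology $\Kh(L)$. Put
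\[
\delta=j-i.
\]
Re-orienting a diagram leaves the complex unchanged, but adds the change in writhe to $\delta$.

We need the following facts from \cite{rasmussen}. After inverting $H$ the homology is free on canonical generators $\can\theta$, one for each orientation $\theta$. When the gradings are taken with respect to $\theta$, the generator $\can\theta$ has $i=0$. A connected oriented cobordism $S$ between non-empty oriented links induces a map of bidegree $(0,\chi(S))$. It takes the generators for the given orientation and its reverse to unit multiples of the corresponding generators, and it kills all the others. For a knot $K$, the largest quantum degree of a homogeneous non-torsion class is $s(K)+1$.

We also use Ng's bound.

\begin{thm}[\cite{ng}]\label{thm:ng}
If $L$ is an oriented Legendrian link in the standard contact $S^3$, then $\Kh(L)$ vanishes in degrees $\delta<\tb(L)$.
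\end{thm}

\subsection{The weighted complex}
The following construction is that of \cite{bs}, treated locally as in \cite{gh}; see also \cite{sano}. Give each component of a tangle a \emph{weight}, which is a variable $y$ of bidegree $(2,2)$. Thus weights have $\delta=0$. We will sometimes set two weights equal.

Shade the diagram like a chequerboard. For a half-edge $p$ at a crossing, let $y_p$ be its weight and let $x_p$ be multiplication by $x$ on it. Put $\eta_p=1$ if the shaded region is on the left as one leaves the crossing along $p$, and $\eta_p=-1$ otherwise. Choose two neighbouring half-edges $p,p'$ and set
\[
\zeta=\eta_py_p+\eta_{p'}y_{p'}=\pm(y_p-y_{p'}).
\]
To the crossing attach its two smoothings, with the saddle in the usual direction and $\zeta$ times the saddle in the opposite direction. By neck cutting the square of this operator is $\sum_p\eta_py_px_p$, summed over the four half-edges.

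Now take the tensor product over all crossings. The contributions of the two ends of an edge cancel, so the square of the total operator depends only on the boundary of the tangle. For a link $L$ we obtain a complex $\cY(L)$ of free modules over $\bQ[H,y]$, where $y$ stands for all the weights. Its homology is denoted $\HY(L)$. For two tangles with the same shaded and weighted boundary, the maps between them form a complex. Let $\mathcal H$ be the homology of this complex at $y=0$.

\begin{lem}\label{lem:rigid}
\begin{enumerate}
\item If $\mathcal H$ is concentrated in $i=0$, then setting $y=0$ is a bijection on homotopy classes of maps with $i=0$.
\item Suppose that the part of $\mathcal H$ in some degree $\delta$ is one-dimensional. Then the homotopy classes of maps having the bidegree of this part form a space of dimension at most one.
\end{enumerate}
\end{lem}

\begin{proof}
Filtering by polynomial degree in $y$ gives a spectral sequence which starts at $\mathcal H\otimes\bQ[y]$ and is finite in each bidegree. Both claims follow because each weight has $i=2$ and $\delta=0$.
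\end{proof}

\begin{prop}\label{prop:isotopy}
An isotopy of weighted links in $\mathbb R^3$ induces a homotopy equivalence of weighted complexes, which at $y=0$ is the usual one. Up to homotopy and sign it depends only on the homotopy class of the isotopy relative to its ends.
\end{prop}

\begin{proof}
The tangles in the Reidemeister moves, and in the movie moves which involve only Reidemeister moves, are isotopic to crossingless tangles without closed components. Lemma \ref{lem:rigid} (1) therefore applies to them. The Reidemeister equivalences and the movie move identities of \cite{barnatan} lift uniquely.
\end{proof}

By Gaussian elimination $\cY(L)$ is equivalent to a \emph{minimal model}, namely $\Kh(L)\otimes\bQ[H,y]$ with a differential vanishing modulo $(H,y)$. Both $H$ and the weights have positive degree for $2i-j$. Hence a degree zero endomorphism of the minimal model which is the identity modulo $(H,y)$ is unipotent.

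\subsection{Canonical generators and crossing changes}
After inverting $H$, the complex $\cY(L)$ splits according to the eigenvalue $\pm H$ of $x$ on each edge. If some crossing admits both smoothings in a summand, then that summand is contractible, since the saddle is an isomorphism there. The remaining non-zero summands consist of a single generator $\can\theta$. Thus
\[
\HY(L)[H^{-1}]=\bigoplus_\theta\bQ[H^{\pm1},y]\,\can\theta .
\]
We may therefore speak of the \emph{$\theta$-coefficient} of a class in $\HY(L)$. Its \emph{support} is the set of $\theta$ with non-zero coefficient. The units of $\bQ[H^{\pm1},y]$ are the non-zero rational multiples of powers of $H$.

A Reidemeister map commutes with $x$ on edges outside the disc where the move takes place. So an isotopy sends $\can\theta$ to a unit times the generator for the transported orientation.

There is a \emph{crossing change map} from a positive crossing to a negative one. It is the identity on the oriented smoothing and multiplication by $\zeta$ on the other smoothing, and it has bidegree $(0,-2)$. If $\theta$ preserves both strands or reverses both, this map multiplies $\can\theta$ by a unit. Otherwise it multiplies $\can\theta$ by a unit times $\zeta$. When $\zeta=0$ the map factors through the oriented smoothing.

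\section{Calculating weighted Bar-Natan theory for cables}\label{sec:cables}

Fix an oriented link and a framed component of it, the \emph{companion}. Draw the companion with its framing as the blackboard framing. Replace it by $m$ parallel strands, and insert a braid $b\in B_m$ in a small box which no other strand crosses. Write $\cY(b)$ for the complex of the resulting link. In this section gradings refer to the orientation $+$ in which all the strands follow the companion, unless we say otherwise.

Let $\sigma_1,\ldots,\sigma_{m-1}$ generate $B_m$, and put
\[
J_n=\sigma_{n-1}\cdots\sigma_1\sigma_1\cdots\sigma_{n-1},\qquad F_n=J_2J_3\cdots J_n .
\]
So $F_n$ is the full twist on the first $n$ strands, and $J_n$ commutes with $B_{n-1}$. Let $L_n$ be the link given by $b=F_n^{-1}$, with weights $y_1,\ldots,y_m$ on its strands. We call the last $m-n$ strands \emph{free}. Then $L_1$ is the cable for the given framing, and $L_m$ is the cable for the framing one lower.

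If $c$ commutes with $b$ there is a loop of links which creates $cc^{-1}$, carries $c$ once round the companion, passes it through the box and cancels it. Configuration spaces of the disc are aspherical, so this gives a homomorphism from the centraliser of $b$ to homotopy classes of loops. By Proposition \ref{prop:isotopy} the group $B_n$ acts on $\cY(L_n)$ up to homotopy. The action is semilinear, in that it permutes $y_1,\ldots,y_n$. We remove the sign ambiguity by requiring that $\can+$ be fixed.

We use three local maps $\iota_c$ from the trivial braid to a braid $c$.
\begin{itemize}
\item For $c=\sigma_k^{-1}$, and only when $y_k=y_{k+1}$, include the oriented smoothing.
\item For $c=\sigma_k^{-2}$, create $\sigma_k^{-1}\sigma_k$ and change the positive crossing.
\item For $c=J_n^{-1}$, create $\sigma_{n-1}^{-1}\cdots\sigma_1^{-1}\sigma_1\cdots\sigma_{n-1}$ and change the $n-1$ positive crossings.
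\end{itemize}
The last of these gives a map
\[
\kappa\colon\cY(L_{n-1})\to\cY(L_n)
\]
which lowers $\delta$ by $2(n-1)$.

\begin{lem}\label{lem:natural}
The following hold up to homotopy.
\begin{enumerate}
\item The map $\kappa$ commutes with $B_{n-1}$.
\item $\sigma_{n-1}^2\kappa=\kappa$.
\item $\sigma_{n-1}\kappa=\kappa$ modulo $y_{n-1}-y_n$.
\end{enumerate}
Moreover, if $k<n$ and $\theta$ orients strands $k$ and $k+1$ of $L_n$ alike, then $\sigma_k\can\theta=\can\theta$.
\end{lem}

\begin{proof}
At $y=0$ the complex of maps from the trivial braid to one of the three braids $c$ is a shift of the complex of the closure of $c$. Apart from split unknots, this closure is an unknot or a connected sum of negative Hopf links. Its homology in the highest degree $\delta$ is one-dimensional, and $\iota_c$ has the bidegree of this part. Braid complexes are invertible. So by Lemma \ref{lem:rigid} (2), any two maps of this bidegree from a braid $\beta$ to a braid isotopic to $\beta c$ or $c\beta$ are linearly dependent up to homotopy. All the maps compared below are non-zero on $\can+$, and evaluating there fixes the constants.

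For (1), each step of the loop belonging to $\sigma_k\in B_{n-1}$ commutes with $\kappa$, except possibly the passage through the box. That step commutes with $\kappa$ by the preceding paragraph.

Next let $c$ be $\sigma_k^{-2}$, or $\sigma_k^{-1}$ with $y_k=y_{k+1}$, where $k<n$. Write $F_n^{-1}=bc$, so that $c$ commutes with $b$. The action of $c$, or of its inverse, is given by carrying this copy of $c$ round the companion and then through $b$. Each step passes $c$ over or under a strand, or through $b$. By the first paragraph, creating $c$ before such a step agrees with creating it afterwards. Hence the action of $c$ fixes the map $\iota_c\colon\cY(b)\to\cY(L_n)$.

Take $k=n-1$ and perform the crossing change at $\sigma_{n-1}$ last. This shows that $\kappa$ factors through $\iota_c$ for $c=\sigma_{n-1}^{-2}$, and modulo $y_{n-1}-y_n$ it factors through $\iota_c$ for $c=\sigma_{n-1}^{-1}$. This proves (2) and (3).

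For the last claim, $\sigma_k\can\theta$ is a rational multiple of $\can\theta$ for degree reasons. Modulo $y_k-y_{k+1}$, the generator $\can\theta$ is in the image of $\iota_c$ for $c=\sigma_k^{-1}$, so the multiple is $1$.
\end{proof}

To pass from the braid group to the symmetric group we quote two results. The first is due to Grigsby, Licata and Wehrli \cite{glw}; see \cite{rw} for cables inside links. On the rational Khovanov homology of a link containing an $n$-cable, the maps induced by the $\sigma_k$ can be signed so as to define an action of $\sym n$ which factors through the Temperley--Lieb algebra. The irreducible constituents of this action have Young diagrams with at most two rows.

The second is due to Drinfeld \cite{drinfeld}; see also \cite{assoc}. Let $P_n$ be the pure braid group and complete $\bQ B_n$ with respect to the augmentation ideal of $P_n$. The completion contains elements $s_k\in\widehat{\bQ P_n}\,\sigma_k$ which generate a copy of $\sym n$, and elements $t_{kl}\in\widehat{\bQ P_n}$, such that
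\begin{equation}\label{eq:assoc}
\sigma_k=\Phi_k^{-1}\,s_k\,e^{t_{k,k+1}/2}\,\Phi_k,\qquad
\Phi_k=\Phi(t_{1k}+\cdots+t_{k-1,k},\,t_{k,k+1}).
\end{equation}
Here $s_k$ commutes with $t_{k,k+1}$, and $\Phi$ is a rational associator, which is a non-commutative power series with $\Phi(A,0)=1$. These elements are compatible with the inclusions $B_{n-1}\subset B_n$.

\begin{prop}\label{prop:sym}
The group $\sym n$ acts strictly and semilinearly on the minimal model of $\cY(L_n)$, with the following properties.
\begin{enumerate}
\item The constituents of $\Kh(L_n)$ have at most two rows.
\item The group permutes the summands generated by the $\can\theta$. A transposition of two strands which $\theta$ orients alike fixes $\can\theta$.
\item If $v\in\HY(L_{n-1})$ is $\sym{n-1}$-invariant, then so is $u=\kappa(v)$. The class of $u$ in the homology of $\cY(L_n)/(y_{n-1}-y_n)$ is fixed by $s_{n-1}$.
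\end{enumerate}
\end{prop}

\begin{proof}
The first $n$ strands of $L_n$ form a cable. On $\Kh(L_n)$ our action agrees with that of \cite{glw}, possibly after changing the sign of every $\sigma_k$. So $P_n$ acts trivially on $\Kh(L_n)$, and its augmentation ideal acts nilpotently on the minimal model. The elements $s_k$ therefore define an action of $\sym n$ up to homotopy. Automorphisms homotopic to the identity form a unipotent group over $\bQ$, and an extension of a finite group by such a group splits. So the action lifts to a strict one.

After inverting $H$, a pure braid multiplies each $\can\theta$ by a scalar, and the scalar is $1$ by unipotence. Hence $s_k$ and $\sigma_k$ agree on the localised homology. Part (2) now follows from Lemma \ref{lem:natural} for adjacent strands, and by conjugation in general.

The fixed class $\can+$ survives setting $y=0$, so $\Kh(L_n)$ contains the trivial representation. If our signs were opposite to those of \cite{glw}, every constituent would have at most two columns. This is impossible for $n\geq3$, and for $n\leq2$ there is nothing to prove. This gives (1).

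The first claim of (3) follows from Lemma \ref{lem:natural} (1). For the second, let $U\subset\HY(L_n)$ be the image of $\kappa$. The group $P_n$ is generated by $P_{n-1}$ and the $B_{n-1}$-conjugates of $\sigma_{n-1}^2$, so it preserves $U$. Write $t=t_{n-1,n}$. By \eqref{eq:assoc} we have
\[
t=\Phi_{n-1}\log(\sigma_{n-1}^2)\,\Phi_{n-1}^{-1},
\]
so $t$ annihilates $U$ by Lemma \ref{lem:natural} (2). Every monomial of $\Phi_{n-1}-1$ contains $t$, so $\Phi_{n-1}$ is the identity on $U$. Thus $s_{n-1}u=\Phi_{n-1}\sigma_{n-1}u$. The operator $\Phi_{n-1}$ is linear over $\bQ[y]$. By Lemma \ref{lem:natural} (3), modulo $y_{n-1}-y_n$ this class equals $\Phi_{n-1}u=u$.
\end{proof}

The next lemma is the weighted counterpart of the description of symmetric classes in \cite[Section 3]{mt}. Restricting to $y_{n-1}=y_n$ and taking the anti-invariant part plays the role of contracting two strands.

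\begin{lem}\label{lem:divide}
Let $u\in\HY(L_n)$ be homogeneous and $\sym{n-1}$-invariant. Suppose that its class modulo $y_{n-1}-y_n$ is fixed by $s_{n-1}$. Then
\[
u=w_0+y_nw_1+\cdots+y_n^{n-1}w_{n-1},
\]
where the $w_e\in\HY(L_n)$ are homogeneous, $\sym n$-invariant and have $\delta(w_e)=\delta(u)$.
\end{lem}

\begin{proof}
Let $M$ be the minimal model. Let $M^-$ be the part of $M/(y_{n-1}-y_n)$ which is invariant under $\sym{n-2}$ and anti-invariant under $s_{n-1}$. We claim that
\[
0\longrightarrow\bigoplus_{e=0}^{n-1}y_n^e\,M^{\sym n}\longrightarrow M^{\sym{n-1}}\xrightarrow{\;1-s_{n-1}\;}M^-\longrightarrow0
\]
is exact. Since taking invariants commutes with homology, the lemma then follows from the long exact sequence.

Exactness does not involve the differential, $H$, or the weights other than $y_1,\ldots,y_n$. As an equivariant module $M$ is a sum of modules $E\otimes\bQ[H,y]$ with $E$ irreducible. By Proposition \ref{prop:sym} (1), each $E$ is a summand of the permutation representation on the $p$-element subsets of $\{1,\ldots,n\}$ for some $p$. So it suffices to take $M$ to be this permutation representation tensored with $\bQ[y_1,\ldots,y_n]$.

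In that case $M^{\sym n}$ is the ring $R$ of polynomials which are symmetric in two groups of $p$ and $n-p$ variables. Let $f_1,f_2\in R[T]$ be the monic polynomials having these two groups as roots. A subset either contains $n$ or does not, and this splits $M^{\sym{n-1}}$ into two summands. Only subsets containing exactly one of $n-1$ and $n$ contribute to $M^-$. With $T$ acting as $y_n$, the sequence becomes
\[
0\to R[T]/(f_1f_2)\to R[T]/(f_1)\oplus R[T]/(f_2)\to R[T]/(f_1,f_2)\to0,
\]
where the last non-zero map is the difference. This is exact because $f_1$ and $f_2$ have no common factor in the polynomial ring $R[T]$.
\end{proof}

Fix an orientation $\theta$, and fix some components outside the cable which we also regard as free. Call a homogeneous class \emph{adapted} if its $\theta$-coefficient is a unit and every orientation in its support agrees with $\theta$ on all free components.

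\begin{prop}\label{prop:step}
Let $2\leq n\leq m$. If $v\in\HY(L_{n-1})$ is adapted and $\sym{n-1}$-invariant, then there is an adapted $\sym n$-invariant class $w\in\HY(L_n)$ with $\delta(w)=\delta(v)-2(n-1)$.
\end{prop}

\begin{proof}
Put $u=\kappa(v)$. It has the same support as $v$. Let $\theta_k$ denote the orientation of strand $k$, and set
\[
f(T)=\prod_{k<n,\ \theta_k\neq\theta_n}(T-y_k).
\]
The $\theta$-coefficient of $u$ is $\lambda f(y_n)$ for a unit $\lambda$. By Proposition \ref{prop:sym} (3) and Lemma \ref{lem:divide} we can write $u=\sum_ey_n^ew_e$. Let $g_e$ be the $\theta$-coefficient of $w_e$, and put $g(T)=\sum_eg_eT^e$.

For $k\leq n$ let $\rho_k$ be the transposition of $k$ and $n$, with $\rho_n=1$. Then $\rho_ku=\sum_ey_k^ew_e$, so the $\theta$-coefficient of $\rho_ku$ is $g(y_k)$. We compute it a second time. If $\theta_k=\theta_n$, it is $\lambda f(y_k)$ by Proposition \ref{prop:sym} (2). If $\theta_k\neq\theta_n$, then $\rho_k\theta$ disagrees with $\theta$ on strand $n$, which is free in $L_{n-1}$. So $\rho_k\theta$ is not in the support of $u$, and the coefficient is $0=\lambda f(y_k)$.

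Thus $g$ and $\lambda f$ have degree less than $n$ and agree at $y_1,\ldots,y_n$, so they are equal. Take $w=w_e$ with $e=\deg f$. Its $\theta$-coefficient is $\lambda$.

Finally suppose that $\theta'$ disagrees with $\theta$ on a component which is free in $L_n$. Then no $\rho_k\theta'$ is in the support of $u$. The same interpolation shows that the $\theta'$-coefficient of every $w_e$ is zero. So $w$ is adapted.
\end{proof}

Now let $\Lambda=\Lambda_1\cup\cdots\cup\Lambda_l$ be an oriented Legendrian link in the standard contact $S^3$. Give $\Lambda_k$ the framing $\tb(\Lambda_k)-1$, and let $Q$ be the quadratic form of the linking matrix. For $\underline m=(m_1,\ldots,m_l)$ let $C$ be the $\underline m$-cable, and put $|\underline m|=\sum m_k$. An orientation $\theta$ of $C$ determines $\alpha\in\bZ^l$, where $\alpha_k$ counts the strands along $\Lambda_k$ with sign.

\begin{thm}\label{thm:class}
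Grade the Bar-Natan homology of $C$ using $\theta$. It contains a homogeneous class with non-zero $\theta$-coefficient and with
\[
i=0,\qquad j\geq Q(\alpha)+|\underline m|.
\]
\end{thm}

\begin{proof}
We use the orientation $+$ for gradings until the last step. Let $C'$ be the cable for the contact framing. It is a Legendrian link, made of push-offs of $\Lambda$, with
\[
\tb(C')=Q(\underline m)+\sum m_k^2 .
\]
Choose a cycle in the minimal model of $\cY(C')$ whose localised class is a power of $H$ times $\can\theta$. By Theorem \ref{thm:ng}, every homogeneous chain with $\delta<\tb(C')$ is divisible by $H$. If $Hz$ is a cycle then so is $z$. Dividing repeatedly, we get a class with $\delta\geq\tb(C')$ and support $\{\theta\}$.

Treat the components of $\Lambda$ in turn, regarding the strands along the later ones as free. For $\Lambda_k$, apply Proposition \ref{prop:step} with $n=2,\ldots,m_k$. This lowers the framing by one and lowers $\delta$ by $m_k(m_k-1)$. We end with a class in $\HY(C)$ whose $\theta$-coefficient is a unit and for which
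\[
\delta\geq Q(\underline m)+|\underline m|.
\]
Set $y=0$, which leaves that coefficient unchanged. Passing from the orientation $+$ to $\theta$ changes the writhe, and hence $\delta$, by $Q(\alpha)-Q(\underline m)$. In the new grading the class has $i=0$, because $\can\theta$ does.
\end{proof}

\section{Surfaces in Legendrian handlebodies}\label{sec:handle}

A \emph{Legendrian handlebody} is a four-manifold obtained from $B^4$ by attaching two-handles along a Legendrian link, each with framing $\tb-1$. Such a manifold is Stein, but we do not use this. The gauge theoretic model for the next proposition is the adjunction inequality of Lisca and Mati\'c \cite{lm}.

\begin{prop}\label{prop:handle}
Every Legendrian handlebody satisfies \eqref{eq:adj}.
\end{prop}

\begin{proof}
Put the removed ball inside the zero-handle. After an isotopy $\Sigma$ meets the $k$'th two-handle in $m_k$ parallel copies of its core. If all $m_k$ are zero, the claim is Rasmussen's genus bound.

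Otherwise delete these discs. What remains is a connected cobordism in $S^3\times I$ from an oriented cable $(C,\theta)$ to the mirror image of $K$, up to reversal. It has Euler characteristic $1-2g(\Sigma)-|\underline m|$, and $Q(\alpha)=[\Sigma]^2$. By Subsection \ref{subsec:bn} it takes the class of Theorem \ref{thm:class} to a non-torsion class of quantum degree at least $[\Sigma]^2+1-2g(\Sigma)$. This degree is at most $-s(K)+1$.
\end{proof}

\begin{cor}\label{cor:tubes}
A connected sum of Legendrian handlebodies and copies of $S^1\times S^3$ satisfies \eqref{eq:adj}.
\end{cor}

\begin{proof}
By general position, circles and arcs can be moved off $\Sigma$ and a push-off of it. Surgery on circles removes the summands $S^1\times S^3$. Deleting neighbourhoods of arcs which join the boundary components then turns the connected sum into a boundary connected sum, which is a Legendrian handlebody. Neither operation changes $K$, $g(\Sigma)$ or $[\Sigma]^2$.
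\end{proof}

\section{Closed four-manifolds}\label{sec:closed}

We need a cobordism from a three-manifold to itself whose iterates all lie in Legendrian handlebodies. It comes from a commutator relation of Korkmaz and Ozbagci \cite{ko}. Relations of this kind were used in \cite{bv,dkp} to construct arbitrarily large Stein fillings.

Let $P$ be the surface of genus two with one boundary component, viewed as a neighbourhood of a chain of curves $c_1,c_2,c_3,c_4$. Let $d_1,d_2$ be the boundary curves of a neighbourhood of $c_1\cup c_2\cup c_3$. Write $T_c$ for the positive Dehn twist about $c$. The chain relations are
\[
(T_{c_1}T_{c_2}T_{c_3})^4=T_{d_1}T_{d_2},\qquad (T_{c_1}T_{c_2}T_{c_3}T_{c_4})^{10}=T_\partial .
\]
Put
\[
\omega=(T_{c_3}^{-1}T_{c_2}T_{c_3})(T_{c_1}T_{c_2}T_{c_3})^3,\qquad \mu=T_\partial^2\,T_{c_1}T_{d_2}^{-1}.
\]
Then $\omega$ is a product of ten positive twists about non-separating curves, and $T_{c_1}T_{c_3}\omega=T_{d_1}T_{d_2}$. Both $c_1\cup d_2$ and $d_1\cup c_3$ have connected complement. So there is a diffeomorphism $\nu$ fixing $\partial P$ with $\nu(c_1)=d_1$ and $\nu(d_2)=c_3$. The curves $c_1,c_3,d_1,d_2$ are disjoint and $T_\partial$ is central, so
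\[
\mu\omega=T_\partial^2\,T_{d_1}T_{c_3}^{-1}=\nu\mu\nu^{-1}.
\]

Let $Y$ be the open book with page $P$ and monodromy $\mu$. Attach ten two-handles to $Y\times I$ along the curves of $\omega$, placed on successive pages, with framing one less than the page framing. The new boundary has monodromy $\mu\omega$, so $\nu$ identifies it with $Y$. This gives a cobordism $W$ from $Y$ to itself. Write $W^N$ for $N$ copies of $W$ stacked together. For $d\geq2$ let $X_d$ be the closed oriented manifold obtained by gluing the two ends of $W^d$.

\begin{lem}\label{lem:W}
\begin{enumerate}
\item The manifold $Y$ bounds a simply connected manifold $Z$ such that $Z\cup W^N$ is a Legendrian handlebody for all $N\geq0$.
\item The cobordism $W^N$ is simply connected for $N\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $T_\partial$ is central, we may conjugate its factorisation so that it begins with $T_{d_2}$. Hence $T_{d_2}^{-1}T_\partial$ is a product of positive twists about non-separating curves. It follows that $\mu$ is $T_{c_1}T_{c_2}T_{c_3}T_{c_4}$ followed by such a product. Let $Z$ be the Lefschetz fibration over the disc given by this factorisation.

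The fibration $Z\cup W^N$ has the further factors $\nu^k\omega\nu^{-k}$ for $0\leq k<N$. Its first four vanishing cycles give $B^4$, with an open book on $S^3$ which is a positive stabilisation of the disc. The remaining vanishing cycles are non-separating curves on distinct pages of this open book. They can therefore be made Legendrian in the standard contact structure, with contact framing equal to page framing \cite{ao,etnyre}. This proves (1).

The group $\pi_1(W^N)$ is a quotient of $\pi_1(P)$ in which $c_1,c_2,c_3$ die, and for $N\geq2$ so does $\nu(c_2)$. The quotient of the free group $\pi_1(P)$ by $c_1,c_2,c_3$ is $\bZ$, the quotient map being intersection number with $d_1$. The curve $\nu(c_2)$ meets $\nu(c_1)=d_1$ once. This proves (2).
\end{proof}

\begin{prop}\label{prop:homeo}
If $d\geq2$ is not divisible by four, then $X_d$ is homeomorphic to
\[
S_d=(S^1\times S^3)\,\#\,2d\,\CP\,\#\,8d\,\CPb .
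\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:W} (2) we have $\pi_1(X_d)=\bZ$. Counting handles gives $\chi(X_d)=10d$, so $b_2(X_d)=10d$.

The bindings sweep out a torus in $X_d$. The complement of a neighbourhood $T^2\times D^2$ of this torus is a Lefschetz fibration over $T^2$ with fibre $P$. Capping off the fibres glues in $T^2\times D^2$ in another way. It produces a closed genus two Lefschetz fibration with $10d$ non-separating vanishing cycles and no others. By Matsumoto's formula \cite{matsumoto} this has signature $-\frac35\cdot10d$. By Novikov additivity $X_d$ has signature $\sigma=-6d$. This is not divisible by eight, so the intersection form is odd.

Hambleton and Teichner \cite{ht} show that a closed oriented four-manifold with fundamental group $\bZ$ and $b_2-|\sigma|\geq6$ is homeomorphic to the connected sum of $S^1\times S^3$ and a simply connected manifold. Here $b_2-|\sigma|=4d\geq8$. The simply connected summand has an odd indefinite form and trivial Kirby--Siebenmann invariant. By Freedman's classification \cite{freedman} it is homeomorphic to $2d\,\CP\#8d\,\CPb$.
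\end{proof}

\begin{thm}\label{thm:adj}
Let $X$ be a connected sum of finitely many of the manifolds $X_d$. If a knot $K\subset\partial X^\circ$ bounds a smooth, connected, oriented surface $\Sigma\subset X^\circ$, then
\[
s(K)+[\Sigma]^2\leq2g(\Sigma).
\]
\end{thm}

\begin{proof}
Choose one copy of $Y$ in each summand, along which that summand was glued up. We may assume that these copies miss the removed ball and the connected sum spheres, and are transverse to $\Sigma$. Cutting $X$ along them gives a cobordism $U$ from a disjoint union of copies of $Y$ to itself.

Stack $N$ copies of $U$. Attach $Z$ to each copy of $Y$ at the bottom and $W^2$ to each copy at the top, and call the result $V_N$. It is obtained from a disjoint union of manifolds $Z\cup W^{Nd+2}$ by removing pairs of balls and inserting tubes $S^3\times I$. By Lemma \ref{lem:W} and Corollary \ref{cor:tubes}, the manifold $V_N$ satisfies \eqref{eq:adj}.

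The surface $\Sigma$ meets each copy of $Y$ in an oriented link. Since $Z$ and $W^2$ are simply connected, this link bounds an oriented surface in each of them. Fix such caps. The $N$ copies of the cut surface, together with the caps, form an oriented surface $\Sigma_N$ in $V_N$ with $N$ balls removed. Its boundary consists of $N$ copies of $K$. Writing $O(1)$ for a quantity bounded independently of $N$, we have
\[
\chi(\Sigma_N)=N\chi(\Sigma)+O(1),\qquad[\Sigma_N]^2=N[\Sigma]^2+O(1).
\]
For the second equation, close up $\Sigma$ inside the ball and choose a generic push-off. Repeat this push-off in every layer and extend it over the caps in a fixed way.

The number of closed components of $\Sigma_N$ is also $O(1)$. Indeed, suppose that cutting divides $\Sigma$ into $r$ pieces. As $\Sigma$ is connected, each piece is joined to the piece containing $K$ by a chain of at most $r$ pieces. So a closed component lies in the caps and the first and last $r$ layers.

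Join the $N$ balls along arcs to make a single ball, adding $N-1$ bands to $\Sigma_N$ along these arcs. Then tube each closed component to the rest. We obtain a connected surface of genus $Ng(\Sigma)+O(1)$, in the same homology class, whose boundary is the connected sum of $N$ copies of $K$. Since $s$ is additive, \eqref{eq:adj} for $V_N$ gives
\[
Ns(K)+N[\Sigma]^2\leq2Ng(\Sigma)+O(1).
\]
Divide by $N$ and let $N$ tend to infinity.
\end{proof}

\begin{thm}\label{thm:exotic}
Suppose that $d\geq2$ is not divisible by four. Then $X_d$ is homeomorphic but not diffeomorphic to $S_d$. For every $k\geq1$, the same is true of the connected sums $\#_kX_d$ and $\#_kS_d$.
\end{thm}

\begin{proof}
The homeomorphisms come from Proposition \ref{prop:homeo}. With either orientation, $\#_kS_d$ has both $\CP$ and $\CPb$ as summands. A trefoil is unknotted by one crossing change, so it bounds a null-homologous disc in one of these two punctured manifolds. Hence the right-handed trefoil, which has $s=2$, bounds a null-homologous disc in $(\#_kS_d)^\circ$. By Theorem \ref{thm:adj} it bounds no such disc in $(\#_kX_d)^\circ$.
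\end{proof}

\begin{cor}
Rasmussen's invariant distinguishes two smooth structures on the closed oriented four-manifold $(S^1\times S^3)\#4\CP\#16\CPb$.
\end{cor}

\begin{thebibliography}{99}

\bibitem{ao} S. Akbulut and B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001), 319--334.

\bibitem{assoc} D. Bar-Natan, \emph{On associators and the Grothendieck--Teichmuller group, I}, Selecta Math. 4 (1998), 183--212.

\bibitem{barnatan} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005), 1443--1499.

\bibitem{bs} J. Batson and C. Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. 164 (2015), 801--841.

\bibitem{bv} R. \.I. Baykur and J. Van Horn-Morris, \emph{Families of contact 3-manifolds with arbitrarily large Stein fillings}, J. Differential Geom. 101 (2015), 423--465.

\bibitem{dkp} E. Dalyan, M. Korkmaz and M. Pamuk, \emph{Arbitrarily long factorizations in mapping class groups}, Int. Math. Res. Not. (2015), 9400--9414.

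\bibitem{drinfeld} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline{\bQ}/\bQ)$}, Leningrad Math. J. 2 (1991), 829--860.

\bibitem{etnyre} J. Etnyre, \emph{Lectures on open book decompositions and contact structures}, Clay Math. Proc. 5 (2006), 103--141.

\bibitem{freedman} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem{gh} E. Gorsky and M. Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022), 587--678.

\bibitem{glw} J. E. Grigsby, A. Licata and S. Wehrli, \emph{Annular Khovanov homology and knotted Schur--Weyl representations}, Compos. Math. 154 (2018), 459--502.

\bibitem{ht} I. Hambleton and P. Teichner, \emph{A non-extended Hermitian form over $\bZ[\bZ]$}, Manuscripta Math. 93 (1997), 435--442.

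\bibitem{ko} M. Korkmaz and B. Ozbagci, \emph{Minimal number of singular fibers in a Lefschetz fibration}, Proc. Amer. Math. Soc. 129 (2001), 1545--1549.

\bibitem{lm} P. Lisca and G. Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997), 509--525.

\bibitem{mt} M. Mackaay and P. Turner, \emph{Bar-Natan's Khovanov homology for coloured links}, arXiv:math/0502445.

\bibitem{mmp} C. Manolescu, M. Marengon and L. Piccirillo, \emph{Relative genus bounds in indefinite four-manifolds}, Math. Ann. 390 (2024), 1481--1506.

\bibitem{mmsw} C. Manolescu, M. Marengon, S. Sarkar and M. Willis, \emph{A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds}, Duke Math. J. 172 (2023), 231--311.

\bibitem{mn} C. Manolescu and I. Neithalath, \emph{Skein lasagna modules for 2-handlebodies}, J. Reine Angew. Math. 788 (2022), 37--76.

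\bibitem{matsumoto} Y. Matsumoto, \emph{Lefschetz fibrations of genus two: a topological approach}, in Topology and Teichm\"uller spaces, World Scientific, 1996, 123--148.

\bibitem{nahm} G. Nahm, \emph{The Rasmussen $s$-invariant and exotic 4-manifolds}, arXiv:2602.20138.

\bibitem{ng} L. Ng, \emph{A Legendrian Thurston--Bennequin bound from Khovanov homology}, Algebr. Geom. Topol. 5 (2005), 1637--1653.

\bibitem{rasmussen} J. Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. 182 (2010), 419--447.

\bibitem{ren} Q. Ren, \emph{Lee filtration structure of torus links}, arXiv:2305.16089.

\bibitem{rw} Q. Ren and M. Willis, \emph{Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.

\bibitem{sano} T. Sano, \emph{$y$-ified Khovanov homology, Koszul duality, and knot concordance}, arXiv:2612.02249.

\end{thebibliography}

\end{document}
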